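\documentclass[reqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\BA}{\mathcal B_A}
\newcommand{\br}{\overline\rho}
\newcommand{\bt}{\overline\tau}
\newcommand{\eps}{\varepsilon}
\newcommand{\HW}{\textup{(H$_W$)}}
\newcommand{\HA}{\textup{(H$_A$)}}
\newcommand{\HL}{\textup{(H$_L$)}}
\newcommand{\HG}{\textup{(H$_G$)}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\numberwithin{equation}{section}

\title{The optimal rate of convergence for an anisotropic nonlocal porous medium equation with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the porous medium equation with quadratic confinement and pressure given by an anisotropic Riesz kernel of homogeneity $-s$. Carrillo, Guimar\~aes, Padilla-Garza and Shu proved convergence to equilibrium, without a rate, for $s\in(d-2,d)\cap(0,5]$. Under their positivity hypotheses we prove exponential convergence, with the optimal rate, for every $d\geq2$ and every $s\in(d-2,d)$. For the isotropic kernel this gives the sharp rate for the Caffarelli--V\'azquez equation in every dimension. The proof rests on an exact formula for the production of a local porous medium entropy along the nonlocal flow. We also show that positivity of the kernel and of its Fourier transform forces the energy minimizer to be an ellipsoidal Barenblatt profile if and only if $s\le5$ or $s\geq d-1$.
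\end{abstract}

\section{Introduction}

This paper concerns the large-time behavior of
\begin{equation}\label{eq}
\partial_tu=\nabla\cdot\Bigl(u\nabla\bigl(W*u+\tfrac12|x|^2\bigr)\Bigr),\qquad u(0)=u_0,
\end{equation}
in $\R^d$, $d\geq2$, where
\[
W(x)=|x|^{-s}\,\Omega(x/|x|),\qquad d-2<s<d,
\]
and $\Omega\in C^\infty(\Sp)$ is even and positive. The equation is the Wasserstein gradient flow of
\[
\E(\rho)=\frac12\iint W(x-y)\,d\rho(x)\,d\rho(y)+\frac12\int|x|^2\,d\rho .
\]

For constant $\Omega$, \eqref{eq} is the fractional-pressure equation of Caffarelli and V\'azquez \cite{CV1} in self-similar variables. Convergence to a steady profile was proved in \cite{CV2}, and the profile was computed in \cite{BIK}. In one dimension, Carrillo, Huang, Santos and V\'azquez \cite{CHSV} found the sharp exponential rate by displacement convexity. That argument does not extend to $d\geq2$, and they left this case open. We know of no earlier rate for $d\geq2$. The recent rates for Riesz flows in \cite{CCCF,LR} concern compact manifolds and positive equilibria, where there is no free boundary.

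\medskip
{\bf 1. Steady states.-}
If $W$ and $\widehat W$ are positive and $s\le5$, the minimizer of $\E$ is a Barenblatt profile on an ellipsoid \cite{CS,FMMRSV}. The potential inside an ellipsoid is known for all $s$ \cite{MRST}, but the minimizer for $s>5$ is left open there. Carrillo, Guimar\~aes, Padilla-Garza and Shu \cite[Theorem 3]{CGPS} showed that for $s\le5$ the minimizer is the only bounded continuous steady state, provided the inverse $L$ of $f\mapsto W*f$ obeys a maximum principle. Theorem \ref{thm:steady} removes the restriction $s\le5$. It also shows that for $5<s<d-1$ positivity of $W$ and $\widehat W$ alone does not give an ellipsoidal minimizer.

\medskip
{\bf 2. Long-time asymptotics.-}
The closest earlier result is \cite[Theorem 5]{CGPS}. It gives convergence to equilibrium, by compactness, when $s\le5$ and both $L$ and $A=-\Delta L^{-1}$ have positive kernels. Theorem \ref{thm:main} gives exponential convergence under the same hypotheses, for all $s$, at the rate given by the spectral gap of the linearized equation. For a class of kernels that contains the isotropic one, the hypothesis on $L$ is not needed and the result holds for every weak solution.

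Our Lyapunov functional is not $\E$. The equilibrium is also the Barenblatt profile of a \emph{local} porous medium equation with a suitable exponent, and we use the entropy $\Phi$ of that equation \cite{CT,Otto}. Its production along \eqref{eq} is a nonlocal functional $Q$, and the equilibria of all masses form an ordered family of critical points of $Q$. This lets us write $Q$ as the integral of an explicit kernel (Theorem \ref{thm:entropy}). The formula is a calibration of the kind built for nonlocal functionals by Cabr\'e, Erneta and Felipe-Navarro \cite{CEF1,CEF2}. Pairing one functional with the gradient flow of another is an idea we take from \cite{MMS,CCL}. No regularity of the free boundary is needed.

\medskip
{\bf 3. Organization of the paper.-}
Section \ref{sec:main} states the results and Section \ref{sec:prelim} contains three auxiliary lemmas. The three theorems are proved in Sections \ref{sec:steady}, \ref{sec:entropy} and \ref{sec:rate}.

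\section{Main results}\label{sec:main}

We set
\[
\sigma=\frac{d-s}2\in(0,1),\qquad b=1-\sigma,\qquad m=1+\frac1b>2 .
\]
Then $\widehat W(\xi)=|\xi|^{-2\sigma}\widetilde\Omega(\xi/|\xi|)$ with $\widetilde\Omega$ smooth and even. We always assume
\[
\HW\qquad \Omega>0\quad\text{and}\quad\widetilde\Omega>0 .
\]
Thus $\langle g,h\rangle_W=\iint W(x-y)g(x)h(y)$ is a scalar product, with norm $\|\cdot\|_W$. Unless stated otherwise, constants $c,C>0$ depend only on $W$.

By \cite[Section 3]{CGPS}, the operators $Af=-\Delta W*f$ and $L=(W*\cdot)^{-1}$ have the form $\mathrm{p.v.}\int(f(x)-f(y))K(x-y)\,dy$. Their kernels $K_A=\Delta W$ and $K_L$ are even, smooth off the origin, and homogeneous of degrees $-d-2b$ and $-d-2\sigma$. The hypotheses of \cite{CGPS} are
\[
\HA\quad K_A>0,\qquad\qquad\HL\quad K_L>0 .
\]
Each implies $\widetilde\Omega>0$. We write $\BA(f,g)=\frac12\iint(f(x)-f(y))(g(x)-g(y))K_A(x-y)$.

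A \emph{weak solution} is a narrowly continuous curve of probability measures that solves \eqref{eq} in distributions, has locally bounded second moment, and lies in $L^2(0,T;H^b(\R^d))$ for all $T$. We use one further result of \cite{CGPS}, whose confinement $|x|^2$ reduces to ours by rescaling $W$ and time.

\begin{quote}
\textbf{(R)} \cite[Theorems 1 and 4]{CGPS}. Assume \HA, \HL\ and $d-2<s<d$. If $u_0$ is a probability density with $\E(u_0)<\infty$ and $\int u_0\log u_0<\infty$, the minimizing-movement scheme yields a weak solution, which we call \emph{variational}. There are $\eta_0\in(0,1)$ and $C$, depending only on $W$, such that $\|u(t)\|_{C^{\eta_0}(\R^d)}\le C$ for $t\geq1$.
\end{quote}
It enters only in case (b) of Theorem \ref{thm:main}.

For a positive definite symmetric matrix $M$ and $\tau>0$, put
\[
P(x)=\tfrac12x\cdot Mx,\quad E_\tau=\{P<\tau\},\quad\rho_\tau=(\tau-P)_+^b,\quad\omega_\tau=\partial_\tau\rho_\tau=b(\tau-P)^{-\sigma}\mathbf 1_{E_\tau}.
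\]
An \emph{ellipsoidal profile} is a probability density of the form $\rho_\tau$. A continuous probability density $\rho$ is a \emph{steady state} if $W*\rho+\frac12|x|^2$ is locally constant on $\{\rho>0\}$.

\begin{theorem}[Steady states]\label{thm:steady}
Let $d\geq2$ and $d-2<s<d$.
\begin{enumerate}
\item[(i)] Among ellipsoidal profiles $\E$ has a unique minimizer $\br$, and $\br$ is a steady state.
\item[(ii)] If \HA\ or \HL\ holds, or if $s\geq d-1$, then $\br$ is the unique minimizer of $\E$ among all probability measures.
\item[(iii)] If \HL\ holds, $\br$ is the only bounded continuous steady state.
\item[(iv)] If $5<s<d-1$, there is a kernel satisfying \HW\ for which no ellipsoidal profile minimizes $\E$.
\end{enumerate}
\end{theorem}

Together with \cite[Theorem 1.1]{FMMRSV}, which covers $s\le5$, items (ii) and (iv) give the last assertion of the abstract.

From now on $M$ and $\bt$ are the parameters of $\br=\rho_{\bt}$, and $E=E_{\bt}$. For a probability density $\rho$ define
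\begin{gather*}
\Phi(\rho)=\int\Bigl(\frac{\rho^m}m+P\rho\Bigr)-\int\Bigl(\frac{\br^m}m+P\br\Bigr),\qquad\Psi=\rho^{1/b}+P,\qquad G(z)=-Mz\cdot\nabla W(z),\\
Q(\rho)=\frac1{1+b}\Bigl(\BA(\rho^m,\rho)-d\int\rho^m\Bigr)+2\int P\rho-\frac12\iint G(x-y)\rho(x)\rho(y).
\end{gather*}
Let $\Gamma_\rho$ be the nonnegative measure
\[
d\Gamma_\rho=\mathbf 1_{\{\Psi(y)<\tau'<\tau<\Psi(x)\}}\,\omega_\tau(x)\,\omega_{\tau'}(y)\,d\tau\,d\tau'\,dx\,dy .
\]
Our last condition is
\[
\HG\qquad G>0\quad\text{in }\R^d\setminus\{0\}.
\]

\begin{theorem}[Entropy production]\label{thm:entropy}
Assume \HA.
\begin{enumerate}
\item[(i)] Every weak solution satisfies $u(t)\in L^q$ for all $t>0$ and $1\le q<\infty$. If $0\le t_1<t_2$ and $\Phi(u(t_1))<\infty$, then
\[
\Phi(u(t_2))+\int_{t_1}^{t_2}Q(u(t))\,dt=\Phi(u(t_1)).
\]
\item[(ii)] For every probability density $\rho\in L^{m+1}$ with finite second moment,
\begin{equation}\label{rep}
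Q(\rho)=\int\Bigl[\frac{(\tau-P(x))+(\tau'-P(y))}b\,K_A(x-y)+G(x-y)\Bigr]d\Gamma_\rho .
\end{equation}
\item[(iii)] If \HG\ holds, then $Q(\rho)\geq c_0\Phi(\rho)$ for these $\rho$, where $c_0=\bt^{-1}\inf_{2E}G>0$. Hence $\Phi(u(t))\le e^{-c_0t}\Phi(u_0)$ for every weak solution.
\end{enumerate}
\end{theorem}

The optimal rate is the spectral gap
\[
\lambda_*=\inf\Bigl\{\frac{\|\nabla\cdot(\br\nabla\phi)\|_W^2}{\int\br|\nabla\phi|^2}:\ \phi\text{ a nonconstant polynomial}\Bigr\}.
\]

\begin{theorem}[Asymptotic convergence with the optimal rate]\label{thm:main}
Let $d\geq2$ and $d-2<s<d$, and assume \HA. Then $0<\lambda_*\le1$. Moreover $\lambda_*=1$ if $\widetilde\Omega$ is constant or uniformly close to a positive constant. There are $C_*,\eps_0>0$, depending only on $W$, with the following property. Let $u$ be a weak solution, and suppose that one of these holds:
\begin{enumerate}
\item[(a)] \HG;
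\item[(b)] \HL, and $u$ is variational;
\item[(c)] $\Phi(u_0)\le\eps_0$.
\end{enumerate}
Then
\begin{equation}\label{rate}
\Phi(u(t))\le C_*\,e^{-2\lambda_*(t-t_1)}\,\Phi(u(t_1))\qquad\text{for }0\le t_1\le t .
\end{equation}
Consequently, for $t\geq1$,
\begin{equation}\label{norms}
\|u(t)-\br\|_{L^1}+W_2(u(t),\br)+\bigl(\E(u(t))-\E(\br)\bigr)^{1/2}\le C\,\Phi(u(1))^{1/2}e^{-\lambda_*t},
\end{equation}
where $W_2$ is the Wasserstein distance and $\Phi(u(1))<\infty$. In case (b), $u(t)\to\br$ exponentially in $C^\beta(\R^d)$ for every $\beta<\min\{\eta_0,b\}$.

The rate is optimal. There are bounded, compactly supported $u_0$ satisfying (c) such that every weak solution starting from $u_0$ has $\liminf_{t\to\infty}e^{\lambda_*t}\|u(t)-\br\|_{L^1}>0$.
\end{theorem}

Case (b) is the setting of \cite[Theorem 5]{CGPS} without the restriction $s\le5$. The isotropic kernel falls under (a), with $\lambda_*=1$. In the variables of \cite{CV1}, where time is $T=(e^{(s+2)t}-1)/(s+2)$, the $L^1$ distance to the self-similar solution is then $O(T^{-1/(s+2)})$.

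\begin{remark}
If the orthogonal symmetries of $W$ act irreducibly on $\R^d$, uniqueness in Theorem \ref{thm:steady}(i) makes $M$ a multiple of the identity. Then $G$ is a positive multiple of $W$, and \HG\ holds. For example, let $d=2$, $s=1$ and $\Omega=1+\frac1{16}\cos4\theta$. By the formulas in \cite[Example 1]{CGPS}, the angular parts of $K_A$ and $K_L$ are positive multiples of $\Omega''+\Omega$ and $(1/\Omega)''+1/\Omega$. The first is positive and the second is negative at $\theta=\pi/4$. So case (a) covers kernels for which \HL\ fails.
\end{remark}

We do not know whether \HA\ alone gives convergence from all data, whether \HA\ forces $\lambda_*=1$, or whether $C_*=1$ for the isotropic kernel. Nor do we prove the inequality between $\E$ and its own dissipation asked for in \cite{CHSV}.

\section{Preliminaries}\label{sec:prelim}

The first lemma is proved by restriction to lines, as in \cite{AJS}. Its case $p=1$ is contained in \cite{MRST}. We write $[w^j]$ for the coefficient of $w^j$ in an expansion at $w=0$.

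\begin{lemma}[Potentials on ellipsoids]\label{lem:poly}
Let $M$ be any positive definite matrix and $p$ a polynomial. Then $W*(p\,\omega_\tau)$ is bounded and continuous on $\R^d$, and in $E_\tau$ it is a polynomial of degree at most $\deg p$. In particular,
\[
W*\omega_\tau=\gamma:=\frac{b\pi}{2\sin\pi\sigma}\int_{\Sp}\Omega(\theta)P(\theta)^{-\sigma}d\theta\qquad\text{in }E_\tau .
\]
\end{lemma}

\begin{proof}
A ball of radius $r$ has $\omega_\tau$-mass $O(r^{d-\sigma})$, and $d-\sigma>s$. This gives boundedness and continuity. In polar coordinates,
\begin{equation}\label{lines}
W*g(x)=\frac12\int_{\Sp}\Omega(\theta)\int_\R|r|^{2\sigma-1}g(x+r\theta)\,dr\,d\theta .
\end{equation}
For $x\in E_\tau$ write $\tau-P(x+r\theta)=P(\theta)(r_+-r)(r-r_-)$ with $r_-<0<r_+$. Then $r_++r_-$ is linear in $x$, and $r_+r_-$ is quadratic.

The function $z^{j-1}(1-r_+/z)^{-\sigma}(1-r_-/z)^{-\sigma}$ is holomorphic off $[r_-,r_+]$. Shrinking a large circle onto this segment gives, for integers $j\geq0$,
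\[
\int_{r_-}^{r_+}\frac{|r|^{2\sigma-1}r^j\,dr}{((r_+-r)(r-r_-))^{\sigma}}=\frac\pi{\sin\pi\sigma}\,[w^j]\bigl((1-r_+w)(1-r_-w)\bigr)^{-\sigma}.
\]
The right side is a polynomial in $x$ of degree at most $j$. The coefficient of $r^j$ in $p(x+r\theta)$ has degree at most $\deg p-j$. Hence
\begin{equation}\label{coef}
W*(p\,\omega_\tau)(x)=\frac{b\pi}{2\sin\pi\sigma}\int_{\Sp}\frac{\Omega(\theta)}{P(\theta)^\sigma}\,[w^0]\frac{p(x+\theta/w)}{((1-r_+w)(1-r_-w))^{\sigma}}\,d\theta
\end{equation}
has degree at most $\deg p$.
\end{proof}

The second lemma is a form of the maximum principle of \cite[Section 4]{CGPS}.

\begin{lemma}[Maximum principle]\label{lem:mp}
Assume \HL. Let $g\in L^1$ be continuous near $x_0$, and let $w=W*g$ be continuous and vanish at infinity. If $w$ has a positive global maximum at $x_0$, then $g(x_0)>0$.
\end{lemma}

\begin{proof}
Let $w_\eps$ be a mollification of $w$, and let $\psi\geq0$ be a Schwartz function with a strict global maximum at $x_0$. For $\delta>0$, the function $h=w_\eps+\delta\psi$ has a maximum point $x_\eps$, and $x_\eps\to x_0$ as $\eps\to0$. There $Lh(x_\eps)\geq\int_{|z|>1}(h(x_\eps)-h(x_\eps+z))K_L(z)\,dz$. Letting $\eps\to0$ and then $\delta\to0$ gives $g(x_0)\geq\int_{|z|>1}(w(x_0)-w(x_0+z))K_L(z)\,dz>0$.
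\end{proof}

For $\varphi\in C^2$ with bounded Hessian, put
\[
\mathcal C_\varphi(g)=\frac12\iint(\nabla\varphi(x)-\nabla\varphi(y))\cdot\nabla W(x-y)\,g(x)g(y).
\]
The kernel is bounded by $C\|D^2\varphi\|_\infty W(x-y)$.

\begin{lemma}[Symmetrized weak form]\label{lem:weak}
If $g\in L^1\cap H^b$, then $\nabla W*g\in H^\sigma$. If also $g\nabla\varphi\in L^2$, then $\int g\,\nabla\varphi\cdot\nabla W*g=\mathcal C_\varphi(g)$. Every weak solution satisfies
\begin{equation}\label{weak}
\frac d{dt}\int\varphi\,u=-\int u\,x\cdot\nabla\varphi-\mathcal C_\varphi(u).
\end{equation}
\end{lemma}

\begin{proof}
The multiplier of $\nabla W*$ has size $|\xi|^{1-2\sigma}$, which is square integrable near $0$, and $1-2\sigma+\sigma=b$. This gives the first claim. The identity is clear for an even mollification $W_\eps$ of $W$. It passes to the limit because $|z||\nabla W_\eps(z)|\le CW(z)$ and $\||g|\|_W\le C\|g\|_{L^1\cap L^2}$. This proves \eqref{weak} for $\varphi\in C_c^\infty$. The general case follows by cutting off and mollifying $\varphi$, which keeps its Hessian bounded.
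\end{proof}

\section{Proof of Theorem \ref{thm:steady}}\label{sec:steady}

\step{1: the profile}
The ellipsoidal profiles are the images of the probability density $\rho_*=c(1-|x|^2)_+^b$ under the maps $x\mapsto\Sigma^{1/2}x$, with $\Sigma$ positive definite. By Plancherel's theorem in polar coordinates, their energy is
\[
e(\Sigma)=c_1\int_{\Sp}\widetilde\Omega(\theta)(\theta\cdot\Sigma\theta)^{-s/2}d\theta+c_2\operatorname{tr}\Sigma,\qquad c_1,c_2>0.
\]
On the closed cone $\Sigma\geq0$, this function is lower semicontinuous, coercive, and strictly convex where finite. It therefore has a unique minimizer $\Sigma$. If $\Sigma\nu=0$ for a unit vector $\nu$, then $\theta\cdot\Sigma\theta\le C|\theta-\nu|^2$. Since $s+2>d-1$, the derivative of $e(\Sigma+\eps I)$ at $\eps=0^+$ would be $-\infty$. So $\Sigma$ is positive definite and defines a profile $\br=\rho_{\bt}$.

We have $\nabla\rho_\tau=-\omega_\tau Mx$ and $\rho_\tau=\int_0^\tau\omega_{\tau'}d\tau'$. By Lemma \ref{lem:poly}, $W*\br$ is $C^1$ and equals $\gamma\bt-\frac12x\cdot Sx$ in $E$, for a symmetric matrix $S$. The first variation under $x\mapsto x+\eps Nx$ gives $\int\br\,Nx\cdot(x-Sx)=0$ for all matrices $N$. Hence $S=I$, which proves (i). By scaling, for every $\tau>0$,
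\begin{equation}\label{zeta}
\zeta_\tau:=W*\rho_\tau+\tfrac12|x|^2-\gamma\tau=0\quad\text{in }E_\tau,\qquad\zeta_{r^2\tau}(rx)=r^2\zeta_\tau(x).
\end{equation}
We write $\zeta=\zeta_{\bt}$.

\step{2: minimality}
Under each hypothesis of (ii) we claim that
\begin{equation}\label{cap}
W*\omega_\tau<\gamma\qquad\text{outside }\overline{E_\tau}.
\end{equation}
The function $W*\omega_\tau$ is continuous, equals $\gamma$ on $\overline{E_\tau}$, and vanishes at infinity. If \eqref{cap} failed, it would have a global maximum at an exterior point. Under \HA\ its Laplacian is positive there, which is impossible. Under \HL, Lemma \ref{lem:mp} excludes it.

If $s\geq d-1$, then $|r|^{2\sigma-1}$ is nonincreasing in $|r|$. So for exterior $x$, the inner integral in \eqref{lines} does not decrease when $x$ is moved to the nearer end of the chord. There it is a Beta integral, equal to $b\pi P(\theta)^{-\sigma}/\sin\pi\sigma$. An open set of lines through $x$ misses $E_\tau$, and \eqref{cap} follows.

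Now $\partial_\tau\zeta_\tau=W*\omega_\tau-\gamma$, and $\zeta_\tau(x)=0$ for $\tau>P(x)$. Together with the scaling in \eqref{zeta}, this gives
\begin{equation}\label{out}
\zeta_\tau>0,\qquad x\cdot\nabla\zeta_\tau=2\zeta_\tau+2\tau(\gamma-W*\omega_\tau)>0\qquad\text{outside }\overline{E_\tau}.
\end{equation}
Item (ii) follows from
\begin{equation}\label{split}
\E(\rho)-\E(\br)=\tfrac12\|\rho-\br\|_W^2+\int\zeta\,d\rho .
\end{equation}

\step{3: uniqueness}
We shorten the sliding argument of \cite{CGPS}. Let $\rho$ be a bounded continuous steady state and $V=W*\rho+\frac12|x|^2$. Fix $\tau<\bt$. The function
\[
w=W*(\rho-\rho_\tau)=V-\zeta_\tau-\gamma\tau
\]
is continuous and vanishes at infinity. As $T\to\infty$,
\[
\int w\,\omega_T=\int(\rho-\rho_\tau)\,W*\omega_T\to\gamma\Bigl(1-\int\rho_\tau\Bigr)>0 .
\]
So $w$ has a positive maximum, attained on a nonempty closed set $Z$.

If $x\in Z$, Lemma \ref{lem:mp} gives $\rho(x)>\rho_\tau(x)\geq0$. Hence $V$ is constant near $x$, and $\zeta_\tau$ has a local minimum at $x$. By \eqref{out}, $x\in\overline{E_\tau}$. All nearby points of $\overline{E_\tau}$ then lie in $Z$. By connectedness $Z=\overline{E_\tau}$, so $\rho\geq\rho_\tau$. Letting $\tau\uparrow\bt$ and comparing masses proves (iii).

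\step{4: the counterexample}
Let $5<s<d-1$. We have $\widehat\rho_*(\xi)=c|\xi|^{-s/2-1}J_{s/2+1}(|\xi|)$. As in \cite{FMMRSV}, Fourier inversion in polar coordinates gives, for smooth even $\widetilde\Omega$ of any sign,
\begin{equation}\label{F}
W*\rho_*(x)=\int_{\Sp}\widetilde\Omega(\nu)F(x\cdot\nu)\,d\nu,\qquad F(t)=c\int_\R|r|^{s/2-2}J_{s/2+1}(|r|)e^{irt}dr .
\end{equation}
Here $F$ is an even distribution. By the asymptotic expansion of the Bessel function, it is smooth off $\pm1$. Inserting a Gaussian factor shows that \eqref{F} holds whenever the image of $\widetilde\Omega\,d\nu$ under $\nu\mapsto x\cdot\nu$ has a smooth density near $\pm1$.

For large $r$, $r^{s/2-2}J_{s/2+1}(r)=c\,r^{(s-5)/2}\cos(r-\phi_0)+O(r^{(s-7)/2})$ for some phase $\phi_0$. By the Riemann--Lebesgue lemma, uniformly for $\psi$ in bounded subsets of $C_c^\infty(-1,1)$,
\begin{equation}\label{Lam}
\begin{gathered}
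\Bigl\langle F,\psi\Bigl(\frac{\cdot-1}\eps\Bigr)\Bigr\rangle=\eps^{(5-s)/2}\bigl(\Lambda(\psi)+o(1)\bigr),\\
\Lambda(\psi)=c\int_\R|r|^{(s-5)/2}e^{i\phi_0\operatorname{sgn}r}\,\widehat\psi(-r)\,dr .
\end{gathered}
\end{equation}
Take $\psi=\psi_0(y)\cos(Ny+\phi)$ with $\psi_0(0)\ne0$, a suitable phase $\phi$, and $N$ large. Since $s>5$, the number $\Lambda_0=\Lambda\bigl((4-2y)^{(d-3)/2}\psi\bigr)$ can be made arbitrarily negative while $|\psi|\le\frac12$.

For such a $\psi$, small $\eps$ and $R=1+2\eps$, define $W=W_0+W_1$ by
\[
\widetilde\Omega_0=1,\qquad\widetilde\Omega_1(\nu)=\sum_{i=1}^d\psi\Bigl(\frac{R|\nu_i|-1}\eps\Bigr).
\]
The summands live on disjoint caps of measure $O(\eps^{(d-1)/2})$, so $\widetilde\Omega\geq\frac12$. Compose the $d$-th term of $\widehat W_1$ with $(\xi',\xi_d)\mapsto(\sqrt\eps\,\xi',\xi_d)$. The result is homogeneous and bounded in every $C^k(\Sp)$, uniformly in $\eps$. So this term contributes at most $C_\psi\eps^{(d-1)/2}|(\sqrt\eps\,x',x_d)|^{-s}$ to $|W_1(x)|$. The other terms are alike, and $|\Omega_1|\le C_\psi\eps^{(d-1-s)/2}$. Since $s<d-1$, \HW\ holds for small $\eps$.

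By symmetry $\br$ is a dilate of $\rho_*$. Up to a dilation and a positive factor, $\zeta$ is $Z_0+Z_1$, where $Z_i$ is $W_i*\rho_*$ minus the quadratic polynomial it equals in the unit ball. Since $\rho_*\in C^b$, we have $Z_0\in C^{1,\sigma}_{\rm loc}$. Thus $Z_0(Re_d)\le C_0\eps^{1+\sigma}$, with $C_0$ independent of $\psi$.

The polynomial in $Z_1$, and the terms $i\neq d$ of $W_1*\rho_*(Re_d)$, involve $F$ only near $0$. They are $O(\eps^{(d-1)/2})=o(\eps^{1+\sigma})$. The term $i=d$ is
\[
\frac{2|\mathbb S^{d-2}|}R\Bigl\langle F,\psi\Bigl(\frac{t-1}\eps\Bigr)\Bigl(1-\frac{t^2}{R^2}\Bigr)^{\frac{d-3}2}\Bigr\rangle=2|\mathbb S^{d-2}|\,\eps^{1+\sigma}(\Lambda_0+o(1)),
\]
by \eqref{Lam}. Choose first $\psi$ and then $\eps$ so that $Z_0+Z_1<0$ at $Re_d$. Then $\zeta$ is negative somewhere. By \eqref{split}, moving a little mass there lowers the energy below $\E(\br)$. This proves (iv).\qed

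\section{Proof of Theorem \ref{thm:entropy}}\label{sec:entropy}

\step{1: the entropy balance}
We use the commutator estimate of \cite{CET}. Let $\beta\in C^2[0,\infty)$ be convex, with $\beta(0)=\beta'(0)=0$ and $\beta''$ compactly supported. Put $\pi(r)=r\beta'(r)-\beta(r)$. Take the mollifier $\eta=ce^{-\sqrt{1+|x|^2}}$ and write $g_\eps=g*\eta_\eps$. Then $|\nabla u_\eps|\le u_\eps/\eps$, so $|\beta''(u_\eps)\nabla u_\eps|\le C_\beta/\eps$. With $w=\nabla W*u\in L^2(0,T;H^\sigma)$,
\[
\frac d{dt}\int\beta(u_\eps)=-\BA(\pi(u_\eps),u_\eps)+d\int\pi(u_\eps)-\int\beta''(u_\eps)\nabla u_\eps\cdot(r_\eps+r'_\eps),
\]
where $r_\eps=(uw)_\eps-u_\eps w_\eps$ and $r_\eps'=(xu)_\eps-xu_\eps$.

Writing $\delta_zg=g(\cdot+z)-g$, we have
\[
\|r_\eps\|_{L^1}\le\tfrac12\iint\eta(y)\eta(y')\|\delta_{\eps(y-y')}u\|_{L^2}\|\delta_{\eps(y-y')}w\|_{L^2}\,dy\,dy'.
\]
Now $|z|^{-b}\|\delta_zu\|_{L^2}$ is at most $C\|u\|_{H^b}$ and tends to $0$ with $z$, while $|z|^{-\sigma}\|\delta_zw\|_{L^2}\le C\|w\|_{H^\sigma}$. As $b+\sigma=1$, dominated convergence gives $\int_0^T\|r_\eps\|_{L^1}dt=o(\eps)$. Also $\|\nabla u_\eps\|_{L^2}\|r'_\eps\|_{L^2}\le C\eps^b\|u\|_{H^b}^2$. Finally, $u_\eps\to u$ strongly and $\pi(u_\eps)\to\pi(u)$ weakly in $L^2(0,T;H^b)$. Hence, if $u(t_1)$ and $u(t_2)$ are densities,
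\[
\int\beta(u(t_2))+\int_{t_1}^{t_2}\BA(\pi(u),u)=\int\beta(u(t_1))+d\int_{t_1}^{t_2}\!\!\int\pi(u).
\]

Let $q\geq2$ and $u(t_1)\in L^q$. Take $\beta''(r)=q(q-1)r^{q-2}h(r/k)$, where $h$ is a nonincreasing cutoff equal to $1$ near $0$. Then $\pi\le(q-1)\beta$, and $\beta,\pi,\pi'$ increase with $k$. Gronwall's lemma bounds $\|u(t)\|_{L^q}$ locally uniformly for a.e.\ $t>t_1$, hence for all $t>t_1$ by narrow continuity. Monotone convergence then gives
\begin{equation}\label{Lq}
\int u(t_2)^q+(q-1)\int_{t_1}^{t_2}\BA(u^q,u)=\int u(t_1)^q+d(q-1)\int_{t_1}^{t_2}\!\!\int u^q .
\end{equation}
The inequality $(x^q-y^q)(x-y)\geq c_q(x^{(q+1)/2}-y^{(q+1)/2})^2$, \HA\ and the Sobolev inequality give
\begin{equation}\label{SV}
\BA(\rho^q,\rho)\geq c_q\|\rho\|_{L^{(q+1)d/(d-2b)}}^{q+1}.
\end{equation}
So $u(t)\in L^{q+1}$ for a.e.\ $t>t_1$. Since $u(t)\in L^2$ for a.e.\ $t$, induction gives the first claim of (i). For the second, divide \eqref{Lq} with $q=m$ by $m$, note that $(m-1)/m=1/(1+b)$, and add \eqref{weak} with $\varphi=P$.

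\step{2: the calibration}
Put $f=\rho^m/(1+b)$ and $f_\tau=\rho_\tau^m/(1+b)$. Then $\partial_\tau f_\tau=\rho_\tau$ and $\nabla f_\tau=-\rho_\tau Mx$. The function $\Psi(x)$ is the level at which the family $\rho_\tau$ meets $\rho$ at $x$:
\begin{equation}\label{layers}
\rho=\int_0^\Psi\omega_\tau\,d\tau,\qquad f=\int_0^\Psi\rho_\tau\,d\tau,\qquad\frac{\rho^m}m+P\rho=\int_0^\Psi\tau\,\omega_\tau\,d\tau .
\end{equation}
In $E_\tau$, \eqref{zeta} gives $\nabla W*\rho_\tau=-x$. Therefore
\begin{equation}\label{EL}
A\rho_\tau=d,\qquad Af_\tau=\nabla\cdot W*(\rho_\tau Mx)=Mx\cdot\nabla W*\rho_\tau+G*\rho_\tau=G*\rho_\tau-2P\qquad\text{in }E_\tau .
\end{equation}

Let $h(\tau,\tau')$ be a finite sum of products of absolutely continuous functions of $\tau$ and of $\tau'$, with $h(0,0)=0$. Follow the diagonal up to $\min\{a,a'\}$, and then a coordinate direction. This gives
\begin{equation}\label{path}
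h(a,a')=\int_0^a\partial_1h(\tau,\tau)\,d\tau+\int_0^{a'}\partial_2h(\tau,\tau)\,d\tau-\iint_{\Delta}\partial_1\partial_2h,
\end{equation}
where $\Delta=\{a'<\tau'<\tau<a\}\cup\{a<\tau<\tau'<a'\}$.

Apply this with $a=\Psi(x)$, $a'=\Psi(y)$ and $h=\rho_\tau(x)\rho_{\tau'}(y)$. For any even kernel $k$ with $|k|\le CW$ we obtain
\begin{equation}\label{calG}
\frac12\iint k(x-y)\rho(x)\rho(y)=\int\!\!\int_0^{\Psi}\omega_\tau\;k*\rho_\tau\,d\tau\,dx-\int k(x-y)\,d\Gamma_\rho .
\end{equation}
All terms converge absolutely, because $W*\rho_\tau\le\gamma\tau$.

Next take $h=(f_\tau(x)-f_{\tau'}(y))(\rho_\tau(x)-\rho_{\tau'}(y))$. Then
\[
-\partial_1\partial_2h=\rho_\tau(x)\omega_{\tau'}(y)+\omega_\tau(x)\rho_{\tau'}(y)=\omega_\tau(x)\omega_{\tau'}(y)\,\mathsf p,\qquad\mathsf p=\frac{(\tau-P(x))+(\tau'-P(y))}b .
\]
Let $K_\eps=K_A\mathbf 1_{\{|z|>\eps\}}$, with associated operator $A_\eps$ and form $\mathcal B_\eps$. Use \eqref{path} with $a=\Psi(x)\wedge T$ and $a'=\Psi(y)\wedge T$, and integrate against $\frac12K_\eps(x-y)$. This yields
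\[
\mathcal B_\eps(f\wedge f_T,\rho\wedge\rho_T)=\int\!\!\int_0^{\Psi\wedge T}\bigl(\rho_\tau A_\eps\rho_\tau+\omega_\tau A_\eps f_\tau\bigr)d\tau\,dx+\int_{\{\tau<T\}}\mathsf pK_\eps\,d\Gamma_\rho .
\]
The function $A_\eps f_1$ is bounded uniformly in $\eps$, since $f_1\in C^{1,b}$ and $1+b>2b$. In $E_1$, with $\delta=\operatorname{dist}(x,\partial E_1)$, we have $|A_\eps\rho_1|\le C\delta^{-b}$. To see this, use $|D^2\rho_1|\le C\delta^{b-2}$ for $|z|<\delta/2$ and $\rho_1\in C^b$ elsewhere. By scaling,
\[
|\rho_\tau A_\eps\rho_\tau+\omega_\tau A_\eps f_\tau|\le C\tau\omega_\tau ,
\]
and the right side is integrable by \eqref{layers}.

Let $T\to\infty$, using $\rho\in L^{m+1}$ on the left, and then let $\eps\to0$. By dominated and monotone convergence, and by \eqref{EL},
\[
\BA(f,\rho)=\int\!\!\int_0^\Psi\bigl(d\,\rho_\tau+\omega_\tau(G*\rho_\tau-2P)\bigr)d\tau\,dx+\int\mathsf pK_A\,d\Gamma_\rho .
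\]
Subtracting \eqref{calG} with $k=G$ and using \eqref{layers} gives \eqref{rep}.

We record a consequence of \eqref{calG} with $k=W$. By \eqref{zeta} and \eqref{layers},
\[
\int W\,d\Gamma_\rho=\gamma\int\Bigl(\frac{\rho^m}m+P\rho\Bigr)-\E(\rho).
\]
Since $\Gamma_{\br}=0$, Theorem \ref{thm:steady}(ii) gives
\begin{equation}\label{EPhi}
0\le\E(\rho)-\E(\br)=\gamma\Phi(\rho)-\int W\,d\Gamma_\rho,\qquad\text{hence}\qquad\int|G|\,d\Gamma_\rho\le C\Phi(\rho).
\end{equation}

\step{3: the inequality}
Put
\[
\mu(\tau)=\int\rho_\tau=(\tau/\bt)^{1+s/2},\qquad a(\tau)=\int\rho\wedge\rho_\tau,
\]
and define $h(\tau)\le\tau$ by $\mu(h(\tau))=a(\tau)$. Then $a'(\tau)=\int_{\{\Psi>\tau\}}\omega_\tau$, and the $\tau$-marginal of $\Gamma_\rho$ is $a'(\mu-a)\,d\tau$.

For $\Gamma_\rho$-almost every point we have $x,y\in E_\tau$. By homogeneity, $G(x-y)\geq(\bt/\tau)^{s/2}\inf_{2E}G$. Moreover $\mu-a\geq\bt^{-1}(\tau/\bt)^{s/2}(\tau-h)$. Dropping the $K_A$ term in \eqref{rep}, we find
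\[
Q(\rho)\geq c_0\int_0^\infty(\tau-h(\tau))\,a'(\tau)\,d\tau .
\]
By \eqref{layers}, $\int\tau a'\,d\tau=\int(\rho^m/m+P\rho)$. Also $\int ha'\,d\tau=\int_0^1\mu^{-1}(r)\,dr$, which is the same quantity for $\br$. So the right side is $c_0\Phi(\rho)$, and (iii) follows from (i).\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:rate}

Throughout this section we assume \HA\ and write $\omega=\omega_{\bt}$.

\subsection{The linearized operator}

For a polynomial $\phi$,
\[
-\nabla\cdot(\br\nabla\phi)=\omega J\phi,\qquad J\phi=Mx\cdot\nabla\phi-b^{-1}(\bt-P)\Delta\phi .
\]
By Lemma \ref{lem:poly}, $\mathcal L\phi=W*(\omega J\phi)|_E$ maps the space $\Pi_j$ of polynomials of degree at most $j$ into itself. Equip the polynomials modulo constants with $(\phi,\psi)=\int\br\nabla\phi\cdot\nabla\psi$. Then
\[
(\mathcal L\phi,\psi)=\langle\omega J\phi,\omega J\psi\rangle_W .
\]
So $\mathcal L$ is symmetric and positive, and it preserves $\mathcal V_j=\Pi_j\ominus\Pi_{j-1}$. Hence there is an orthogonal basis of polynomials $\phi_i$ with $\mathcal L\phi_i=\lambda_i\phi_i$ modulo constants, $\lambda_i>0$, and $\lambda_*=\inf\lambda_i$. By \eqref{zeta}, linear functions have eigenvalue $1$.

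Formulas related to the one in the next proof appear in \cite{DKK}, and for the local equation in \cite{Seis}.

\begin{lemma}[Spectrum]\label{lem:spec}
We have $\lambda_i\to\infty$, so $\lambda_*\in(0,1]$ is an eigenvalue. If $\widetilde\Omega$ is uniformly close to a positive constant, then $\lambda_*=1$.
\end{lemma}

\begin{proof}
First let $\Omega$ be constant, so that $M=\beta I$ for some $\beta>0$. The eigenvalues can be read off from top-degree terms. Let $p=|x|^{2k}Y$, where $Y$ is a homogeneous harmonic polynomial of degree $\ell$, and put $n=k+\ell\geq1$. Up to lower-order terms,
\[
Jp=\beta\bigl(2k+\ell+k(2n+d-2)/b\bigr)p .
\]
In \eqref{coef}, $(1-r_+w)(1-r_-w)=|\theta+wx|^2-2w^2\bt/\beta$. So the top-degree part of $W*(p\omega)$ is $\gamma$ times the Taylor term of degree $2k+\ell$, at $x=0$, of the mean of $p(z)|z|^{-2\sigma}$ over the sphere $|z-x|=1$.

We use $Y(\partial)|z|^{2a}=2^\ell a(a-1)\cdots(a-\ell+1)|z|^{2a-2\ell}Y(z)$, with $a=n-\sigma$ and with $a=n$. The coefficient of $|x|^{2n}$ in the spherical mean of $|z|^{2n-2\sigma}$ is found by applying $\Delta^n$. In terms of rising factorials it is $(b)_n(s/2)_n/(n!\,(d/2)_n)$. Hence the top-degree part of $W*(p\omega)$ is
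\[
\gamma\,\frac{(b)_k(s/2)_n}{k!\,(d/2)_n}\,p .
\]
Linear functions have eigenvalue $1$, so $\beta\gamma=d/s$. The eigenvalues on $\mathcal V_{2k+\ell}$ are therefore
\[
\lambda_{k,\ell}=\frac{(b)_k}{k!}\,\frac{(s/2+1)_{n-1}}{(d/2+1)_{n-1}}\Bigl(2k+\ell+\frac{k(2n+d-2)}b\Bigr).
\]
We have
\[
\frac{\lambda_{0,n+1}}{\lambda_{0,n}}=1+\frac{bn+s/2}{n(n+d/2)},
\]
so $\lambda_{0,n}$ increases strictly from $1$ to $\infty$. For $k\geq1$, the bound $(b)_k/k!\geq b/k$ gives $\lambda_{k,\ell}\geq2\lambda_{0,n}$. This settles the isotropic case.

For general $W$, the map $\phi\mapsto g=\omega J\phi$ sends $\mathcal V_j$ onto the functions in $\omega\Pi_j$ that annihilate $\Pi_{j-1}$, by a dimension count. The Rayleigh quotient of $\phi$ is
\[
\|g\|_W^2\Big/\sup_{\psi\in\Pi_j}\Bigl(2\int g\psi-\int\br|\nabla\psi|^2\Bigr).
\]
A linear map that takes $E$ to a ball carries this set of $g$ to that of the isotropic problem. By \HW, the numerator and the denominator differ from the isotropic ones by bounded factors, independently of $j$. So $\lambda_i\to\infty$. If $\widetilde\Omega$ tends uniformly to a constant, the minimizer of the strictly convex function $e(\Sigma)$ tends to the isotropic one, and these factors tend to $1$. All eigenvalues with $j\geq2$ then exceed $1$.
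\end{proof}

\subsection{Coercivity of the entropy production}

Let $\rho$ be a probability density with $\Phi=\Phi(\rho)<\infty$. Put $v=\rho-\br$ and $\overline f=f_{\bt}$. Since $\int v=0$, \eqref{layers} gives
\begin{equation}\label{Phi}
\Phi=\int\!\!\int_{\bt}^{\Psi}(\tau-\bt)\,\omega_\tau\,d\tau\,dx=\int_E\int_{\br}^{\rho}(r^{m-1}-\br^{m-1})\,dr\,dx+\int_{E^c}\Bigl(\frac{\rho^m}m+(P-\bt)\rho\Bigr).
\end{equation}
The inner integrals are oriented, and all of them are nonnegative. Set $\vartheta=\min\{\frac b{2(2+b)},\frac\sigma d\}$.

\begin{lemma}\label{lem:basic}
We have $\|v\|_{L^1}^2\le C\Phi$ and $\||v|\|_W^2\le4\gamma\Phi$. If $\Phi\le1$, then also
\[
\|f-\overline f\|_{L^1}\le C\Phi^{1/2},\qquad\int_{E^c}\rho\le C\Phi^{1/2+\vartheta}.
\]
\end{lemma}

\begin{proof}
In $E$ the integrand of \eqref{Phi} is at least $\frac12\br^{m-2}v^2$, and $\br^{2-m}=\omega/b$ is integrable. Since $\|v\|_{L^1}\le2\|v\|_{L^1(E)}$, the first bound follows from the Cauchy--Schwarz inequality.

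Write $|v(x)|=\int_{I_x}\omega_\tau(x)\,d\tau$, where $I_x$ is the interval between $\bt$ and $\Psi(x)$. In $\||v|\|_W^2$, symmetry lets us restrict to $|\tau'-\bt|<|\tau-\bt|$ at the cost of a factor $2$. Since $W*\omega_{\tau'}\le\gamma$,
\[
\||v|\|_W^2\le2\int\!\!\int_{I_x}2\gamma|\tau-\bt|\,\omega_\tau\,d\tau\,dx=4\gamma\Phi .
\]

Next, $|\rho^m-\br^m|/m$ is at most $\bt|v|$ plus the integrand of \eqref{Phi}, which gives the third bound. Finally, split $E^c$ at $P=\bt+\delta$ with $\delta\le1$. H\"older's inequality gives $\int_{E^c}\rho\le C\delta^{1-1/m}\Phi^{1/m}+\Phi/\delta$. The choice $\delta=\Phi^{1/(2+b)}$ yields $C\Phi^{(1+b)/(2+b)}$.
\end{proof}

Fix $\varphi_i\in C_c^\infty$ equal to $\phi_i$ near $\overline E$, and put $a_i=\int\varphi_iv$. The next lemma says that $\Phi$ decays fast, except for finitely many modes and for mass away from $E$.

\begin{lemma}[Coercivity]\label{lem:coer}
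There are $n\in\mathbb N$ and a function $0\le\chi\in C^2(\R^d)$, with bounded Hessian and support disjoint from $\overline E$, such that $\nabla\chi\cdot\nabla\zeta\geq2\chi$ and
\[
Q(\rho)\geq3\Phi-C\Bigl(\int\chi\rho+\sum_{i\le n}a_i^2+\Phi^{1+\vartheta}\Bigr)\qquad\text{if }\rho\in L^{m+1}\text{ and }\Phi\le1 .
\]
\end{lemma}

\begin{proof}
\step{1}
For small $\ell>0$ let $\kappa=\min\{K_A,\ell^{-d-2b}\}$, a bounded Lipschitz function. By \eqref{rep} and \eqref{EPhi}, $Q\geq\int\mathsf p\,\kappa\,d\Gamma_\rho-C\Phi$.

Recall that $\mathsf p\,\omega_\tau(x)\omega_{\tau'}(y)=\omega_\tau(x)\rho_{\tau'}(y)+\rho_\tau(x)\omega_{\tau'}(y)$. In the first summand, integrate in $\tau'$ to get $(f_\tau-f)_+(y)$, and keep only $\tau>\bt$. In the second, integrate in $\tau$ to get $(f-f_{\tau'})_+(x)$, and keep only $\tau'<\bt$. Replacing each positive part by its argument, we obtain
\begin{equation}\label{low}
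\begin{aligned}
\int\mathsf p\,\kappa\,d\Gamma_\rho&\geq\int\!\!\int_{\bt}^\Psi\omega_\tau\;\kappa*(f_\tau-f)\,d\tau\,dx\\
&=\int\!\!\int_{\bt}^\Psi\omega_\tau\;\kappa*(f_\tau-\overline f)\,d\tau\,dx-\int v\;\kappa*(f-\overline f).
\end{aligned}
\end{equation}

Suppose $\tau'\geq\bt/2$ and $\operatorname{dist}(x,E_{\tau'})\le\ell/2$. By convexity of $P$, the ball of radius $\ell$ about $x$ contains a ball of radius $c\ell$ on which $\tau'-P\geq c\ell$. Hence $\kappa*\rho_{\tau'}(x)\geq c\ell^{-b}$, with $c$ independent of $\ell$.

Choose $\delta>0$ so that $E_{\bt+\delta}$ lies within distance $\ell/2$ of $E$. Since $f_\tau-\overline f=\int_{\bt}^\tau\rho_{\tau'}d\tau'$, for $x\in E_\tau$ we get
\[
|\kappa*(f_\tau-\overline f)(x)|\geq c\ell^{-b}\begin{cases}|\tau-\bt|,&x\in E_{\bt+\delta},\\ \tau-P(x),&x\notin E_{\bt+\delta},\end{cases}
\]
and this convolution has the sign of $\tau-\bt$. Insert this in \eqref{low}, use \eqref{Phi}, and fix $\ell$ small. Then
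\begin{equation}\label{five}
Q\geq5\Phi-C\int_{E_{\bt+\delta}^c}(P-\bt)\rho-\|\kappa*v\|_{L^\infty}\|f-\overline f\|_{L^1}.
\end{equation}

\step{2}
The functions $\kappa(x-\cdot)$, $x\in\R^d$, form a precompact subset of $C(\overline E)$. So for each $\eps>0$ there is $n$ such that each of them is within $\eps$, on $\overline E$, of a combination of $1,\phi_1,\dots,\phi_n$ with uniformly bounded coefficients. As $\int v=0$,
\[
\|\kappa*v\|_{L^\infty}\le\eps\|v\|_{L^1}+C_\eps\Bigl(\sum_{i\le n}|a_i|+\int_{E^c}\rho\Bigr).
\]
Fix $\eps$ small. By Lemma \ref{lem:basic} and Young's inequality, the last term of \eqref{five} is at most $2\Phi+C(\sum_{i\le n}a_i^2+\Phi^{1+\vartheta})$.

\step{3}
By \eqref{out} there is $z_0>0$ with $\zeta\geq2z_0$ outside $E_{\bt+\delta}$. Since $|\nabla\zeta|^2-2\zeta\to2\gamma\bt>0$ at infinity, there is $z_1>z_0$ with $|\nabla\zeta|^2\geq2\zeta$ on $\{\zeta\geq z_1\}$. Again by \eqref{out}, $|\nabla\zeta|^2\geq c_1>0$ on $\{z_0\le\zeta\le z_1\}$.

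Let $h\in C^2$ be convex, affine for large $z$, and equal to $(z-z_0)_+^k$ on $[0,z_1]$, where $k\geq\max\{3,2z_1/c_1\}$. Then $c_1h'\geq2h$ on $[0,z_1]$, and $zh'\geq h$ everywhere. So $\chi=h(\zeta)$ satisfies $\nabla\chi\cdot\nabla\zeta\geq2\chi$. It has bounded Hessian, and $P-\bt\le C\chi$ outside $E_{\bt+\delta}$. The lemma now follows from \eqref{five}.
\end{proof}

\subsection{Convergence}

Write $\Phi(t)=\Phi(u(t))$, $v=u-\br$ and $\mathcal T=\int\chi u$.

\step{1: small entropy}
Expanding \eqref{weak} around $\br$ gives
\begin{equation}\label{exp}
\frac d{dt}\int\varphi\,v=-\int u\,\nabla\varphi\cdot\nabla\zeta+\int v\;W*\nabla\cdot(\br\nabla\varphi)-\mathcal C_\varphi(v).
\end{equation}
Suppose $\Phi\le1$, and take $\varphi=\varphi_i$. The first term is $O(\int_{E^c}u)$, since $\nabla\zeta=0$ in $E$. The bounded function $W*\nabla\cdot(\br\nabla\varphi_i)$ equals $-\lambda_i\varphi_i$ plus a constant in $E$. So the second term is $-\lambda_ia_i+O(\int_{E^c}u)$. The third is $O(\||v|\|_W^2)$. By Lemma \ref{lem:basic},
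\begin{equation}\label{modes}
|\dot a_i+\lambda_ia_i|\le C_i\,\Phi^{1/2+\vartheta}.
\end{equation}

Now take $\varphi=\chi$, with support $F$. The first term of \eqref{exp} is at most $-2\mathcal T$, and the second vanishes. The kernel of $\mathcal C_\chi$ vanishes unless $x$ or $y$ lies in $F$. By \eqref{Phi}, $\int_F((1+|x|^2)u+u^m)\le C\Phi$. In particular $\mathcal T\le C\Phi$, and $\int_Fu^q\le C\Phi$ for $q=2d/(d+2\sigma)\in(1,2)$. The Cauchy--Schwarz and Hardy--Littlewood--Sobolev inequalities give
\[
|\mathcal C_\chi(v)|\le C\|u\mathbf 1_F\|_W\,\||v|\|_W\le C\|u\mathbf 1_F\|_{L^q}\,\Phi^{1/2}\le C\Phi^{1+\sigma/d}.
\]
Together with Theorem \ref{thm:entropy}(i) and Lemma \ref{lem:coer}, this yields
\[
\dot{\mathcal T}\le-2\mathcal T+C\Phi^{1+\vartheta},\qquad\dot\Phi\le-3\Phi+C\Bigl(\mathcal T+\sum_{i\le n}a_i^2+\Phi^{1+\vartheta}\Bigr).
\]

Let $N(t)=\sup_{r\le t}e^{2\lambda_*r}\Phi(r)$, which is continuous. Recall that $\lambda_*\le\min\{1,\lambda_i\}$. As long as $N\le1$, integrating \eqref{modes} and the inequality for $\mathcal T$ gives
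\[
\mathcal T(t)+\sum_{i\le n}a_i(t)^2\le Ce^{-2\lambda_*t}\bigl(\Phi(0)+N(t)^{1+\vartheta}\bigr).
\]
Since $3>2\lambda_*$, the inequality for $\Phi$ then gives $N\le C\Phi(0)+CN^{1+\vartheta}$. By continuity, there are $\eps_1>0$ and $C_1\geq1$ such that
\begin{equation}\label{local}
\Phi(0)\le\eps_1\quad\Longrightarrow\quad\Phi(t)\le C_1e^{-2\lambda_*t}\Phi(0)\quad\text{for all }t\geq0 .
\end{equation}
This applies from any initial time. It proves \eqref{rate} in case (c), with $\eps_0=\eps_1/C_1$.

\step{2: large entropy}
Let $Y=\int\rho^m$. Then $|\iint G\rho\rho|\le C(1+Y)$. By \eqref{SV} and interpolation with $L^1$, $\BA(\rho^m,\rho)\geq cY^{1+1/m}$ when $Y\geq1$. The definition of $Q$ therefore gives $Q\geq2\Phi-C$, and so
\begin{equation}\label{large}
\Phi(t)\le e^{-2t}\Phi(0)+C .
\end{equation}
In particular $\Phi(t)\le C_2$ for $t\geq t_2:=1+\frac12\log(1+\Phi(0))$.

\step{3: reaching small entropy}
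We claim that in cases (a) and (b) there is $T$, depending only on $W$, such that $\Phi(t_3)\le\eps_1$ for some $t_3\in[t_2,t_2+T]$. In case (a) this follows from Theorem \ref{thm:entropy}(iii).

In case (b), $u$ is bounded for $t\geq1$ by (R). So the flux $u(\nabla W*u+x)$ is in $L^2$ on bounded time intervals. Testing with mollifications of $W*u$, and using Lemma \ref{lem:weak}, we get
\[
\frac d{dt}\E(u)=-D(u),\qquad D(\rho)=\int\rho\,|\nabla W*\rho+x|^2 .
\]
By \eqref{EPhi}, some $t_3\in[t_2,t_2+T]$ has $u(t_3)\in H^b$ and $D(u(t_3))\le\gamma C_2/T$. So it suffices to prove the following. If probability densities $\rho^k\in H^b$ are bounded in $C^{\eta_0}$, with $\Phi(\rho^k)\le C_2$ and $D(\rho^k)\to0$, then $\Phi(\rho^k)\to0$.

A subsequence converges locally uniformly, and in every $L^q$ with $q<\infty$, to a bounded continuous probability density $\rho$. The potentials converge uniformly. The gradients $\nabla W*\rho^k+x$ tend to $0$ in $L^2_{\rm loc}(\{\rho>0\})$. So $\rho$ is a steady state, and $\rho=\br$ by Theorem \ref{thm:steady}(iii). By Lemma \ref{lem:weak},
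\[
\Bigl|\int|x|^2\rho^k-\frac s2\|\rho^k\|_W^2\Bigr|=\Bigl|\int\rho^k\,x\cdot(\nabla W*\rho^k+x)\Bigr|\le CD(\rho^k)^{1/2}\to0 .
\]
The left side vanishes for $\br$, so the second moments converge to that of $\br$. Hence $\Phi(\rho^k)\to0$, and the claim follows.

\step{4: conclusion}
The preceding steps can start at any time, so we take $t_1=0$ in \eqref{rate}. By \eqref{local} we may assume $\eps_1<\Phi(0)<\infty$. Then
\[
e^{2\lambda_*t_3}\le e^{2(t_2+T)}\le C\Phi(0).
\]
For $t\le t_3$, \eqref{rate} follows from this and \eqref{large}. For $t\geq t_3$, \eqref{local} gives
\[
\Phi(t)\le C_1\eps_1e^{-2\lambda_*(t-t_3)}\le Ce^{-2\lambda_*t}\Phi(0).
\]

In \eqref{norms}, the $L^1$ norm is controlled by Lemma \ref{lem:basic} and the energy by \eqref{EPhi}. The inequality $W_2^2(\rho,\br)\le C\Phi(\rho)$ holds because $\Phi$ is uniformly displacement convex with minimum at $\br$; see \cite{Otto} and \cite[Lemma 2.4.13]{AGS}. In case (b), $v(t)$ is bounded in $C^{\eta_*}$ for $t\geq1$, where $\eta_*=\min\{\eta_0,b\}$. Interpolation then gives $\|v\|_{C^\beta}\le C_\beta\|v\|_{L^1}^{(\eta_*-\beta)/(d+\eta_*)}$.

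\step{5: optimality}
By Lemma \ref{lem:spec}, some $\phi_i$ has eigenvalue $\lambda_*$. Add a constant so that $\int\br\phi_i=0$, and take $u_0=\br(1+\eps\phi_i)$ with $\eps$ small. Then $\Phi(0)\le C\eps^2$ and $a_i(0)=\eps\int\br\phi_i^2$. By \eqref{modes} and \eqref{local},
\[
|e^{\lambda_*t}a_i(t)-a_i(0)|\le C\eps^{1+2\vartheta}.
\]
For small $\eps$ we conclude that $\|u(t)-\br\|_{L^1}\geq c|a_i(t)|\geq c\,\eps\,e^{-\lambda_*t}$ for all $t\geq0$.\qed

\end{document}
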